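\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,esint}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\b{\beta}
\def\E{\mathcal{E}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\OSC}{\mathrm{OSC}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sym}{sym}

\begin{document}

\title[Continuous metrics with scalar curvature bounded from below]{Continuous metrics with scalar curvature bounded from below: A synthetic characterization of the $C^0$-closure}
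\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We characterize, in every dimension $n\geq 3$, the continuous Riemannian metrics which are uniform limits of smooth metrics with scalar curvature at least $\kappa$. The criterion is that in each admissible chart the harmonic oscillator $-\Delta_g+|x|^2-\tr\sqrt{g^{-1}}$ has ground state energy at most $-\kappa/4$. It involves no derivative of the metric and no smoothing procedure, and it gives an explicit formula for the best scalar curvature lower bound attainable by approximation. Necessity follows from index theory. For sufficiency, we show that the Ricci flow turns the criterion into a classical lower bound, also for bounded measurable metrics close to the Euclidean one. In contrast with the smoothing theorems for distributional scalar curvature, no Sobolev regularity is assumed, and the condition is necessary as well as sufficient.
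\end{abstract}

\maketitle

\section{Introduction}

Lower bounds on scalar curvature are more robust than their definition suggests. Gromov \cite{Gro14} proved that if smooth metrics with $\scal\geq\kappa$ converge uniformly to a smooth metric, then the limit also has $\scal\geq \kappa$. Bamler \cite{Bam16} gave a second proof using Ricci flow. This leads to the following notion.

\begin{defn}\label{defn:approx}
A continuous metric $g$ on a closed manifold has \emph{$\scal(g)\geq\kappa$ in the sense of approximations} if it is a uniform limit of smooth metrics $g_i$ with $\scal(g_i)\geq\kappa$.
\end{defn}

Metrics which can be approximated in this way inherit much of the smooth theory, including torus rigidity \cite{BG19} and, in a non-compact version, the positive mass theorem \cite{MY26a}. The definition, however, offers no way of recognizing them. A basic problem, going back to Gromov \cite{Gro14,Gro23}, is to describe this class by a property of the metric itself.

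Burkhardt-Guim \cite{BG19,BG20} gave a dynamical answer: $g$ belongs to the class exactly when the Ricci flow starting from $g$ has $\scal\geq\kappa$. Among static conditions, the most developed is the distributional lower bound of Lee--LeFloch \cite{LL15}, which requires $g\in W^{1,2}$. It was shown to be sufficient for $g\in W^{1,p}$, $p>n$, by Jiang--Sheng--Zhang \cite{JSZ23}, and for $g\in C^0\cap W^{1,n}$ by Lee--Litzinger--Simon \cite{LLS26}. In dimension three, Fogagnolo--Gatti--Pluda \cite{FGP26a,FGP26b} have introduced a $C^0$-stable lower bound based on the inverse mean curvature flow. Conditions on the volume of small balls are studied in \cite{Gro23,WW26}. We are not aware of a static condition in the literature which is known to be both necessary and sufficient for arbitrary continuous metrics.

The purpose of this work is to give such a condition in all dimensions. By an \emph{$L^\infty$-metric} we mean a measurable metric which is uniformly equivalent to a fixed smooth background metric $h$.

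\begin{defn}\label{defn:osc}
An \emph{admissible chart} on $M^n$ is a diffeomorphism $\Phi:U\to\R^n$ from a relatively compact open set onto $\R^n$ such that $|d\Phi|_h=o(|\Phi|^2)$ as $|\Phi|\to\infty$. For an $L^\infty$-metric $g$, let
\[
\|d\Phi\|_g:=\tr\sqrt{\big(\la d\Phi^j,d\Phi^k\ra_g\big)_{j,k}}
\]
be the trace norm of $d\Phi$, and put
\[
\lambda(g,\Phi):=\inf_{0\neq\phi\in W^{1,2}_0(U)}
\frac{\int_U |d\phi|_g^2+\big(|\Phi|^2-\|d\Phi\|_g\big)\phi^2\,d\vol_g}{\int_U\phi^2\,d\vol_g}.
\]
We say that $g$ satisfies the \emph{oscillator inequality} $\OSC(\kappa)$ on an open set $\Omega$ if $\lambda(g,\Phi)\leq-\kappa/4$ for every admissible chart with $U\Subset\Omega$.
\end{defn}

The model is the operator $-\Delta+|x|^2-n$ on Euclidean space, whose ground state $e^{-|x|^2/2}$ has energy zero. Only the volume measure and the Dirichlet form of $g$ enter the definition. Our main result is the following.

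\begin{thm}\label{thm:main}
Let $g$ be a continuous metric on a closed manifold $M^n$, $n\geq3$, and let $\kappa\in\R$. The following are equivalent:
\begin{enumerate}
\item[(a)] $\scal(g)\geq\kappa$ in the sense of approximations;
\item[(b)] $g$ satisfies $\OSC(\kappa)$ on $M$;
\item[(c)] every point has a neighborhood on which $g$ satisfies $\OSC(\kappa)$;
\item[(d)] the Ricci--DeTurck flow from $g$ has $\scal(g(t))\geq\kappa$ for $t>0$.
\end{enumerate}
In particular, with $g'$ ranging over smooth metrics and $\Phi$ over admissible charts,
\begin{equation}\label{eqn:duality}
\limsup_{\|g'-g\|_{C^0}\to0}\ \min_M\scal(g')=-4\sup_\Phi\lambda(g,\Phi).
\end{equation}
\end{thm}

The equivalence of (a) and (d) is due to Burkhardt-Guim. The theorem can be read as an alternative: either $g$ can be smoothed with $\scal\geq\kappa$, or a single smooth chart shows that it cannot. No spin or other topological assumption is made.

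The main difficulty is to pass from the oscillator inequality to a bound along the flow. This step is local, and it does not require continuity. We write $I$ for the Euclidean metric.

\begin{thm}\label{thm:local}
For $n\geq 3$ there is $\e_0(n)>0$ with the following property. Let $g$ be a measurable metric on $\R^n$ with $\|g-I\|_{L^\infty}\leq\e_0$ which satisfies $\OSC(\kappa)$ on $B_1$, where $|\kappa|\leq\e_0$. Then the Ricci--DeTurck flow from $g$ satisfies
\[
\scal(g(t))(x)\geq\kappa-\frac{\sqrt t}{(\sqrt t+1-|x|)^3}\qquad\text{for } x\in B_1,\ t\in(0,1].
\]
\end{thm}

\begin{rem}
The oscillator inequality is stable under bounded convergence in measure (Lemma~\ref{lma:closed}). Hence Theorem~\ref{thm:local} also characterizes local smoothability for $L^\infty$-metrics close to $I$. We do not treat $L^\infty$-metrics of large oscillation, for which there are topological obstructions to smoothing \cite{CFZ24}, and we do not address Gromov's polyhedral condition.
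\end{rem}

As an application, we find that weak limits produce no new continuous metrics.

\begin{cor}\label{cor:measure}
Let $g_i$ be metrics on a closed manifold $(M^n,h)$, $n\geq 3$, with $\Lambda^{-1}h\leq g_i\leq\Lambda h$ for some $\Lambda>1$. Suppose that each $g_i$ is smooth with $\scal(g_i)\geq\kappa$, or more generally satisfies $\OSC(\kappa)$. If $g_i$ converges in measure to a continuous metric $g$, then $g$ is a uniform limit of smooth metrics with $\scal\geq\kappa$.
\end{cor}

For smooth limits this is a question of Gromov \cite[Section 3.1.3]{Gro23}, answered by Mazurowski--Yao \cite{MY26b} for $n=3$ and by Lee \cite{Lee26} under a small bi-Lipschitz bound. By \cite{LLS26} and Section~\ref{sec:index}, the $g_i$ may also be $L^\infty\cap W^{1,n}$-metrics with distributional scalar curvature at least $\kappa$. No bound on their Sobolev norms is needed.

We also obtain rigidity from a purely local hypothesis.

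\begin{cor}\label{cor:rigid}
Let $M^n$, $n\geq 3$, be closed and connected, and suppose that it has no smooth metric of positive scalar curvature. If a continuous metric $g$ satisfies $\OSC(0)$ near every point, then $(M,d_g)$ is isometric to a smooth Ricci-flat manifold.
\end{cor}

The necessity of the oscillator inequality comes from Witten's deformation \cite{Wit82} of a Dirac operator. Such potentials have been used in scalar curvature geometry by Cecchini--Zeidler \cite{CZ24}, among others, and the trace norm enters as in Brendle's work on polytopes \cite{Bre24}.

To prove sufficiency, we measure the deviation $\b$ of $g$ from flatness at a given point and scale by an elastic energy, as in \cite{LP11}. The rigidity estimate of Friesecke--James--M\"uller \cite{FJM02} provides coordinates realizing this energy. Up to errors of order $\b^2$, the scalar curvature of the flow and the ground state energy are then governed by the same linear expression. These errors are too large to be ignored. The key point is that the second variation of $\lambda$, averaged over the center of the oscillator, is coercive. Wherever the lower bound fails along the flow, this forces $\b^2$ to decay, on average, faster than the square of the scale. A maximum principle argument then shows that the bound cannot fail anywhere.

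\subsection*{Organization of the paper}
Section~\ref{sec:index} proves the oscillator inequality for smooth metrics and their limits. Section~\ref{sec:flow} contains the estimates for the Ricci--DeTurck flow, and Section~\ref{sec:osc} those for the oscillator. Theorem~\ref{thm:local} is proved in Section~\ref{sec:scalar}. Theorem~\ref{thm:main} and its corollaries follow in Section~\ref{sec:approx}.

\section{The oscillator inequality for smooth metrics}\label{sec:index}

Unless indicated otherwise, $C$ and $c$ denote positive constants depending only on $n$. The condition $\OSC(\kappa)$ is invariant under diffeomorphisms. Since $\lambda(r^{-2}g,r\Phi)=r^2\lambda(g,\Phi)$, it becomes $\OSC(r^2\kappa)$ when $g$ is replaced by $r^{-2}g$.

\begin{prop}\label{prop:smooth}
A smooth metric with $\scal(g)\geq\kappa$ on $\Omega$ satisfies $\OSC(\kappa)$ on $\Omega$.
\end{prop}

\begin{proof}
We use an admissible chart to identify $U$ with $\R^n$, so that $\Phi=x$. The function $V:=|x|^2-\|dx\|_g+\kappa/4$ is bounded from below, say by $-C_0<0$. Given a small $\eta>0$, choose $a$ such that $|dx|_g+|\kappa|\leq\eta|x|^2$ for $|x|\geq a$. In that region $V\geq|x|^2/2$.

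Let $\bar g$ be a smooth metric on $\R^n$ which equals $g$ on $B_{4a}$ and is Euclidean outside a compact set. For $T>4a$, let $\Psi:=f(|x|)x/|x|$, where
\[
f(s):=\begin{cases}s,&s\leq2a,\\ \min\{2as/(4a-s),\,T\},&2a<s<4a,\\ T,&s\geq4a.\end{cases}
\]
On $[a,4a]$ we have $f\geq s$ and $0\leq f'\leq2f^2/s^2$, so $|d\Psi|_g\leq C\eta|\Psi|^2$ for $a\leq|x|\leq4a$. For $|x|\geq4a$ we have $|\Psi|=T$ and $|d\Psi|_{\bar g}=O(T)$. Thus, for large $T$, the function $\bar V:=|\Psi|^2-\|d\Psi\|_{\bar g}+\frac14\scal(\bar g)$ satisfies
\begin{equation}\label{eqn:Vbar}
\bar V\geq V\ \text{ on } B_{2a},\qquad \bar V\geq\tfrac12|\Psi|^2\ \text{ outside } B_a.
\end{equation}

Consider the spinor bundle of $\bar g$ with fiber the Clifford algebra $Cl_n$ \cite[II.7]{LM89}, with Clifford multiplication $c$ and Dirac operator $D$. For $v\in\R^n$, put $\hat c(v)s:=(-1)^{\deg s}s\cdot v$. This endomorphism is parallel, symmetric and odd, it anticommutes with $c$, and its square is $|v|^2$. By the Lichnerowicz formula, $B:=D+\hat c(\Psi)$ satisfies
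\[
\|Bs\|_{L^2}^2=\int|\nabla s|^2+\Big(\tfrac14\scal(\bar g)+|\Psi|^2\Big)|s|^2+\sum_j\la c(e_j)\hat c(\nabla_{e_j}\Psi)s,s\ra .
\]
In a basis realizing the singular values of $d\Psi$, the last sum is seen to be at least $-\|d\Psi\|_{\bar g}|s|^2$. Hence $\|Bs\|_{L^2}^2\geq\int|\nabla s|^2+\bar V|s|^2$, and $B:W^{1,2}\to L^2$ is Fredholm.

The operator stays Fredholm as we deform $\bar g$ linearly to $I$, since this deformation is compactly supported. So its graded index can be computed for the metric $I$, following \cite{Wit82}. We have $\Psi=\nabla\varphi$ for a convex $C^{1,1}$-function $\varphi$. Let $e_j$ be an eigenbasis of $\nabla^2\varphi$, with eigenvalues $\sigma_j\geq0$. Then $\sum_jc(e_j)\hat c(\nabla_{e_j}\Psi)$ acts on $e_{j_1}\cdots e_{j_k}$ as $-\Delta\varphi+2(\sigma_{j_1}+\dots+\sigma_{j_k})$. The operator $-\Delta+|\nabla\varphi|^2-\Delta\varphi$ is non-negative with ground state $e^{-\varphi}$, and $\sigma_j=1$ near the origin. So the kernel is spanned by the even section $e^{-\varphi}\cdot1$, and the index is one.

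Therefore $Bs=0$ has a non-zero solution for $\bar g$. By Kato's inequality and \eqref{eqn:Vbar}, $u:=|s|$ does not vanish identically on $B_a$, and
\begin{equation}\label{eqn:u}
\int_{B_{2a}}|du|_g^2+Vu^2\,d\vol_g\leq0 .
\end{equation}
Let $\chi:=\min\{1,(2-|x|/a)^+\}$. On $\mathcal A:=B_{2a}\setminus B_a$ we have $|d\chi|_g\leq4\eta a\leq C\eta\sqrt V$, so that
\[
|d(\chi u)|^2+V\chi^2u^2\leq(1+C\eta)(|du|^2+Vu^2)\quad\text{on }\mathcal A.
\]
Using \eqref{eqn:u} twice, we get
\[
\int|d(\chi u)|^2+V\chi^2u^2\leq C\eta\int_{\mathcal A}|du|^2+Vu^2\leq C\eta C_0\int_{B_a}u^2 .
\]
Thus $\lambda(g,\Phi)+\kappa/4\leq C\eta C_0$, and we let $\eta\to0$.
\end{proof}

\begin{lma}\label{lma:closed}
Suppose that $\Lambda^{-1}h\leq g_i\leq\Lambda h$ and $g_i\to g$ in measure on $\Omega$. If $g_i$ satisfies $\OSC(\kappa_i)$ on $\Omega$ and $\kappa_i\to\kappa$, then $g$ satisfies $\OSC(\kappa)$ on $\Omega$.
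\end{lma}

\begin{proof}
Fix an admissible chart. The potentials $|\Phi|^2-\|d\Phi\|_{g_i}$ are uniformly bounded from below. Hence normalized functions $\phi_i$ with Rayleigh quotient at most $-\kappa_i/4+1/i$ are bounded in $W^{1,2}_0(U)$. After passing to a subsequence, $\phi_i\to\phi$ weakly in $W_0^{1,2}$, strongly in $L^2$ and almost everywhere, and $g_i\to g$ almost everywhere. The gradient term is lower semicontinuous under this convergence, and so is the potential term by Fatou's lemma. So $\phi$ has Rayleigh quotient at most $-\kappa/4$ with respect to $g$.
\end{proof}

\section{Ricci flow smoothing: a priori estimates}\label{sec:flow}

In Sections \ref{sec:flow}--\ref{sec:scalar} we work on $\R^n$ and regard metrics as matrix-valued functions. We use the weights and Gaussians
\[
\omega(y):=(1+|y|^2)^{-\frac{n+3}2},\quad \omega_{x,r}(y):=r^{-n}\omega\Big(\frac{y-x}r\Big),\quad\gamma_r(y):=\frac{e^{-|y|^2/r^2}}{(\pi r^2)^{n/2}} .
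\]
Thus $\gamma_r*\gamma_s=\gamma_{\sqrt{r^2+s^2}}$, and $\gamma_2$ is the heat kernel at time one. For a metric $g$ we put
\[
[g]^2:=\int|g-I|^2\omega\,dy,\qquad\theta:=\sqrt{\det g},\qquad\vartheta:=\theta-1,\qquad H:=\theta g^{-1}-I,
\]
and we define the distribution
\[
\mathcal R_g:=-\partial_j\partial_kH^{jk}-\Delta\vartheta .
\]
To first order in $w:=g-I$, it agrees with the linearized scalar curvature $Lw:=\partial_j\partial_kw_{jk}-\Delta\tr w$.

The Ricci--DeTurck flow with Euclidean background can be written as
\begin{equation}\label{eqn:RDF}
(\partial_t-\Delta)w=Q_0+\Div Q_1,
\end{equation}
where $Q_0=g^{-1}*g^{-1}*\partial w*\partial w$ and $Q_1=(g^{-1}-I)*\partial w$. We recall the following result.

\begin{thm}[\cite{Sim02,KL12}]\label{thm:RDF}
There is $\e_1(n)>0$ such that, if $g$ is smooth with bounded derivatives and $\|g-I\|_{L^\infty}\leq\e\leq\e_1$, then the flow from $g$ exists for all $t\geq0$, has bounded derivatives up to $t=0$, and satisfies
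\[
|\partial^k(g(t)-I)|\leq C_k\,\e\,t^{-k/2}\qquad\text{for all }k\geq0.
\]
It depends Lipschitz continuously on $g$ in the supremum norm.
\end{thm}

If $g$ is only measurable, we mollify it and let $g(t)$, $t>0$, be any subsequential limit of the resulting flows. This flow satisfies the same derivative bounds. If $g$ is uniformly continuous, then $g(t)\to g$ uniformly as $t\to0$. In general $g(t)\to g$ in $L^2_{\loc}$. Indeed, \eqref{eqn:RDF} gives $\frac d{dt}\int|w-w_0|^2\omega\leq C(1+\|\partial w_0\|_{L^\infty}^2)$ for every fixed mollification $w_0$ of $g-I$. The scalar curvature satisfies
\begin{equation}\label{eqn:scal-evo}
(\partial_t-g^{jk}\partial_j\partial_k)\scal=2|\Ric|^2,\qquad|\scal|\leq C\e t^{-1}.
\end{equation}

A \emph{gauge} is an orientation preserving diffeomorphism $F$ of $\R^n$ whose derivatives of every positive order are bounded. If $g$ and $F_*g$ are both $\e$-close to $I$, then $F$ is $(1+C\e)$-bi-Lipschitz. Our first estimate computes the scalar curvature of the flow in any such gauge.

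\begin{prop}\label{prop:flow}
There is $\e_2(n)>0$ such that the following holds. Let $F$ be a gauge with $|F(0)|\leq1$, and suppose that $g$ and $\hat g:=F_*g$ are $\e$-close to $I$ in $L^\infty$, where $\e\leq\e_2$. Then there is a point $a$ with $|a-F(0)|\leq C\e$ and
\[
\big|\scal(g(1))(0)-\mathcal R_{\hat g}*\gamma_2(a)\big|\leq C[\hat g]^2 .
\]
\end{prop}

\begin{proof}
By applying the result to the mollifications of $g$ and passing to the limit, we may assume that $g$ is smooth with bounded derivatives. The flows $g(t)$ and $\hat g(t)$ are turned into complete Ricci flows of bounded curvature by diffeomorphisms which start at the identity and have velocity at most $C\e t^{-1/2}$. These Ricci flows are isometric via $F$, by uniqueness \cite{CZ06}. Hence $\scal(g(1))(0)=\scal(\hat g(1))(a)$ for some $a$ as stated.

Let $w(t):=\hat g(t)-I$. We multiply \eqref{eqn:RDF} by $w\omega$ and use $|w|\leq C\e$ and $|\nabla\omega|\leq C\omega$. Together with Gronwall's inequality, this gives
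\begin{equation}\label{eqn:energy}
\sup_{t\leq1}\int|w|^2\omega+\int_0^1\!\!\int|\partial w|^2\omega\leq C[\hat g]^2 .
\end{equation}
For $t\geq1/4$ we may regard \eqref{eqn:RDF} as a linear homogeneous system for $w$ whose coefficients have bounded derivatives. Interior estimates then yield
\begin{equation}\label{eqn:interior}
|\partial^kw(y,t)|^2\leq C_k[\hat g]^2(1+|y|)^{n+3}\qquad\text{for }t\in[\tfrac12,1].
\end{equation}
We now differentiate Duhamel's formula
\[
w(1)-\gamma_2*w(0)=\int_0^1\gamma_{2\sqrt{1-s}}*(Q_0+\Div Q_1)(s)\,ds
\]
twice at $a$. For $s\leq1/2$ we put the derivatives on the kernel, where they are bounded by $C\omega$, and use \eqref{eqn:energy}. For $s\geq1/2$ we put them on $Q_0$ and $Q_1$ and use \eqref{eqn:interior}. We obtain
\[
|Lw(1)(a)-Lw(0)*\gamma_2(a)|\leq C[\hat g]^2.
\]
By \eqref{eqn:interior}, $\scal(\hat g(1))(a)$ differs from $Lw(1)(a)$ by at most $C[\hat g]^2$. Finally, $Lw(0)-\mathcal R_{\hat g}$ consists of second derivatives of functions bounded by $C|w(0)|^2$.
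\end{proof}

To choose the gauge, we use an invariant measure of non-flatness. For a locally Lipschitz map $v:\R^n\to\R^n$, put $e(v):=\dist^2(Dv\,g^{-1/2},\SO(n))$, and define the \emph{excess}
\[
\E_g(x,r):=\inf_v\int e(v)\,\omega_{x,r}\,dy .
\]
The following properties are immediate. If $\|g-I\|_{L^\infty}\leq\e\leq\e_1$, then $\E_g\leq C\e^2$. Moreover,
\begin{equation}\label{eqn:excess}
\begin{gathered}
\E_g(x,r)\leq e^{C|x-x'|/r}\E_g(x',r),\\
\E_g(y,r)\leq Cr^{-n}(1+|y|)^{n+3}\E_g(0,1)\qquad(r\leq1).
\end{gathered}
\end{equation}
For a $2$-bi-Lipschitz gauge $F$ we have
\begin{equation}\label{eqn:excess-gauge}
\E_g(x,r)\leq C\,\E_{F_*g}(F(x),r).
\end{equation}

We use the rigidity estimate of \cite[Theorem 3.1]{FJM02}: for every ball $B$ and $v\in W^{1,2}(B;\R^n)$, there is $S\in\SO(n)$ with $\int_B|Dv-S|^2\leq C\int_B\dist^2(Dv,\SO(n))$. If $\|g-I\|_{L^\infty}\leq\e$, this gives
\begin{equation}\label{eqn:FJM}
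\fint_B|Dv-S|^2\leq C\fint_Be(v)+C\e^2 .
\end{equation}

\begin{lma}\label{lma:gauge}
If $\|g-I\|_{L^\infty}\leq\e$ with $\e>0$ small depending on $n$, then for every $\eta>0$ there is a gauge $F$ with $F(0)=0$,
\[
\|F_*g-I\|_{L^\infty}\leq C\e\qquad\text{and}\qquad[F_*g]^2\leq C(\E_g(0,1)+\eta).
\]
\end{lma}

\begin{proof}
Let $\b^2:=\E_g(0,1)+\eta$, and choose $v$ with $\int e(v)\omega\leq\b^2$. If $\b\geq\e$, we take $F=\mathrm{id}$. Otherwise let $\rho:=(\e/\b)^{2/3}>1$, so that $\fint_{B_s}e(v)\leq C\e^2$ for $1\leq s\leq2\rho$. By \eqref{eqn:FJM} and the Poincar\'e inequality, there is a rigid motion $P$ with
\[
\fint_{B_{2\rho}}|Dv-DP|^2+\rho^{-2}|v-P|^2\leq C\e^2.
\]
Put $v_1:=P+\chi(v-P)$, where $\chi$ is a standard cutoff which equals one on $B_\rho$ and is supported in $B_{2\rho}$. Since $\e^2\rho^{-3}=\b^2$, we have
\[
\int e(v_1)\omega\leq C\b^2,\qquad\fint_{B_s}e(v_1)\leq C\e^2\quad\text{for all }s\geq1,
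\]
and $e(v_1)\leq C\e^2$ outside $B_{2\rho}$.

Let $Z$ be the union of all open balls $B_s(z)$ on which the mean of $e(v_1)$ exceeds $C_1\e^2$. If $C_1(n)$ is large, such a ball meets $B_{2\rho}$ and has $s<(1+|z|)/10$. So $Z$ is bounded, and $\omega$ is comparable to a constant on $B_{5s}(z)$. By Vitali's lemma, $\int_Z\omega\leq C\b^2/\e^2$.

Let $\sigma:=\dist(\cdot,\R^n\setminus Z)$, let $\varrho$ be a radial mollifier supported in $B_1$, and put
\[
v_2(y):=\int v_1(y+\sigma(y)z)\varrho(z)\,dz .
\]
This map is Lipschitz and equals $v_1$ outside $Z$, where $e(v_2)=e(v_1)\leq C_1\e^2$ almost everywhere. For $y\in Z$, the ball $B_{2\sigma(y)}(y)$ is not contained in $Z$. So \eqref{eqn:FJM} provides a rotation $S$ on it with $\fint|Dv_1-S|^2\leq C\e^2$. As $\int z\varrho\,dz=0$, we find for almost every $y\in Z$ that
\[
|Dv_2(y)-S|=\Big|\int\big(Dv_1(y+\sigma z)-S\big)(I+z\otimes\nabla\sigma)\varrho\,dz\Big|\leq C\e .
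\]
Therefore $e(v_2)\leq C\e^2$ almost everywhere, and $\int e(v_2)\omega\leq C\b^2$.

Let $F$ be a mollification of $v_2$ at a sufficiently small fixed scale. By \eqref{eqn:FJM}, $\dist(DF,\SO(n))\leq C\e$ everywhere, so $F$ is a gauge by Hadamard's theorem. By dominated convergence, $\int e(F)\omega\leq C\b^2$. We translate $F$ so that $F(0)=0$. The lemma follows from $|F_*g-I|^2\circ F\leq Ce(F)$.
\end{proof}

\section{A priori estimates for the oscillator}\label{sec:osc}

We first expand the ground state energy to second order. Write $\la f\ra:=\int f\gamma_1\,dy$, and let $\mathcal H$ be the Hilbert space of functions $u$ with $\la u\ra=0$ and norm $\|u\|^2:=\la|\nabla u|^2\ra$. The Gaussian Poincar\'e inequality and the identity $\la|\nabla u-uy|^2\ra=\la|\nabla u|^2+(n-|y|^2)u^2\ra$ give
\begin{equation}\label{eqn:poincare}
\la(1+|y|^2)u^2\ra\leq C\|u\|^2\qquad\text{for }u\in\mathcal H .
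\end{equation}
To a metric $g$ we associate
\[
J:=\tfrac12\theta\,|g^{-1/2}-I|^2,\qquad N:=H(y,y)-\tfrac12\tr H+\big(|y|^2-\tfrac n2\big)\vartheta,
\]
where $J$ is defined with the Hilbert--Schmidt norm, and the functional
\[
\ell_g(u):=\la Nu-Hy\cdot\nabla u\ra\qquad\text{on }\mathcal H.
\]

\begin{lma}\label{lma:expansion}
Suppose that $\|g-I\|_{L^\infty}\leq\e$ and that $g$ satisfies $\OSC(\kappa)$ on a neighborhood of $\overline{B_K}$. Assume that $\e$, $|\kappa|$ and $K^{-1}$ are small depending on $n$, and put $b^2:=\la(1+|y|^2)|g-I|^2\ra$. Then $\|\ell_g\|\leq Cb$ and
\[
\tfrac14\big(\mathcal R_g*\gamma_1(0)-\kappa\big)\geq\la J\ra-\|\ell_g\|^2-C\big(\e b^2+|\kappa|b+K^{-4}\big).
\]
\end{lma}

\begin{proof}
The bound on $\ell_g$ follows from \eqref{eqn:poincare}. Let $\tau:=|y|^4/K^4$. The map $\Phi:=(1-\tau)^{-2}y$ is an admissible chart on $B_K$, with
\[
|D\Phi-I|\leq C\tau(1-\tau)^{-3},\qquad|\Phi|^2-|y|^2\geq|y|^2\tau(1-\tau)^{-4}.
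\]
Consequently,
\[
\big(|\Phi|^2-\|d\Phi\|_g\big)-\big(|y|^2-\tr g^{-1/2}\big)\geq\tau(1-\tau)^{-4}(|y|^2-C)\geq-C_1K^{-4}.
\]
Put $\mu:=\kappa/4-2C_1K^{-4}$, and write test functions as $\phi=e^{-|y|^2/2}v$. By $\OSC(\kappa)$, there is a compactly supported $v\in W^{1,2}$ with
\begin{equation}\label{eqn:negative}
\mathcal Q(v)+\mu\la\theta v^2\ra<0,
\end{equation}
where
\[
\mathcal Q(v):=\big\la(I+H)(\nabla v-vy,\nabla v-vy)+(|y|^2-\tr g^{-1/2})\theta v^2\big\ra .
\]
Expanding the square in $J$ gives $n-\theta\tr g^{-1/2}=J-\frac12\tr H-\frac n2\vartheta$. Integrating by parts in the Euclidean terms, we obtain the identity
\[
\mathcal Q(v)=\big\la|\nabla v|^2+H(\nabla v,\nabla v)-2vHy\cdot\nabla v+(N+J)v^2\big\ra .
\]
Let $\e':=\e+|\mu|$. By \eqref{eqn:poincare}, $\mathcal Q(u)+\mu\la\theta u^2\ra\geq(1-C\e')\|u\|^2$ for $u\in\mathcal H$. So $\la v\ra\neq0$, and we may normalize $v=1+u$ with $u\in\mathcal H$. Then \eqref{eqn:negative} implies
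\[
0>\la N+J\ra+\mu\la\theta\ra+2\ell_g(u)+2\la(J+\mu\vartheta)u\ra+(1-C\e')\|u\|^2 .
\]
We have $|\la(J+\mu\vartheta)u\ra|\leq C\e'b\|u\|$ and $|\la\theta\ra-1|\leq Cb$. Minimizing over $\|u\|$ gives
\[
\la N\ra+\la J\ra+\mu\leq\|\ell_g\|^2+C\e b^2+C|\mu|b .
\]
It remains to note that $\partial_j\partial_k\gamma_1=(4y_jy_k-2\delta_{jk})\gamma_1$, so that $\la N\ra=-\frac14\mathcal R_g*\gamma_1(0)$.
\end{proof}

Suppose now that $g$ satisfies $\OSC(\kappa)$ on $B_{\rho/2}$, with $\|g-I\|_{L^\infty}$, $|\kappa|$ and $\rho^{-1}$ small. For $|a|\leq\rho/4$ and $0<r\leq2$, we can apply Lemma~\ref{lma:expansion} with $K=\rho/16$ to the metric $g(a+r\,\cdot)$, which satisfies $\OSC(r^2\kappa)$. In particular,
\begin{equation}\label{eqn:crude}
\mathcal R_g*\gamma_r(a)-\kappa\geq-C_r\big((1+|a|)^{n+3}[g]^2+\kappa^2+\rho^{-4}\big).
\end{equation}
Combining \eqref{eqn:crude} for $r=2$ with Lemma~\ref{lma:gauge} and Proposition~\ref{prop:flow}, we obtain a first bound for the flow.

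\begin{lma}\label{lma:crude}
If $g$ satisfies $\OSC(\kappa)$ on $B_\rho$, and $\|g-I\|_{L^\infty}$, $|\kappa|$ and $\rho^{-1}$ are small depending on $n$, then
\[
\scal(g(1))(0)\geq\kappa-C\big(\E_g(0,1)+\kappa^2+\rho^{-4}\big).
\]
\end{lma}

The next proposition is the core of the argument. It says that the excess decays near a point where the scalar curvature of the flow does not exceed $\kappa$.

\begin{prop}\label{prop:decay}
Let $g_i$ be measurable metrics on $\R^n$ with $\|g_i-I\|_{L^\infty}\to0$ which satisfy $\OSC(\kappa_i)$ on $B_{\rho_i}$. Suppose that $\b_i\to0$ and
\begin{enumerate}
\item[(i)] $\E_{g_i}(0,1)+(1+\rho_i)^{-3}\leq\b_i^2$,
\item[(ii)] $\kappa_i=o(\b_i)$,
\item[(iii)] $\scal(g_i(1))(0)\leq\kappa_i$.
\end{enumerate}
Then, after passing to a subsequence, $\E_\infty(y,r):=\limsup_i\b_i^{-2}\E_{g_i}(y,r)$ satisfies
\[
\lim_{r\to0}r^{-2}\int\E_\infty(y,r)e^{-|y|^2}\,dy=0 .
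\]
\end{prop}

\begin{proof}
We pass to subsequences without further mention. Constants may depend on the sequence, but not on $i$, and on $r$ only where indicated. Note that $\rho_i\to\infty$ and $\rho_i^{-4}=o(\b_i^2)$.

Call a sequence of gauges $F_i$ \emph{good} if $F_i(0)\to0$ and the metrics $\hat g_i:=(F_i)_*g_i$ satisfy
\[
\e_i:=\|\hat g_i-I\|_{L^\infty}+\b_i\to0,\qquad[\hat g_i]\leq C\b_i .
\]
Good sequences exist by Lemma~\ref{lma:gauge}. For any good sequence, $\hat g_i$ satisfies $\OSC(\kappa_i)$ on $B_{\rho_i/2}$ for large $i$. Let $H_i,\vartheta_i,J_i$ be associated with $\hat g_i$, and put
\[
m_{i,r}:=\b_i^{-2}\big(\mathcal R_{\hat g_i}*\gamma_r-\kappa_i\big),\qquad0<r\leq1 .
\]
By (iii) and Proposition~\ref{prop:flow}, there are points $a_i\to0$ with
\begin{equation}\label{eqn:mass-upper}
\int m_{i,r}(a)\,\gamma_{\sqrt{4-r^2}}(a-a_i)\,da\leq C .
\end{equation}
On the other hand,
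\begin{equation}\label{eqn:mass-lower}
m_{i,r}(a)\geq-C_r(1+|a|)^{n+3}\qquad\text{for all }a\in\R^n .
\end{equation}
For $|a|\leq\rho_i/4$ this is \eqref{eqn:crude}. For $|a|>\rho_i/4$ it follows from $|m_{i,r}|\leq C_r\b_i^{-2}\leq C_r(1+\rho_i)^3$.

We first arrange that the coordinates are harmonic to first order.

\begin{claim}\label{claim:gauge}
There is a good sequence for which $\b_i^{-1}\Div H_i\to0$ strongly in $W^{-1,2}_{\loc}$ and $\b_i^{-1}\vartheta_i\rightharpoonup0$ weakly in $L^2(\omega)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:gauge}]
Start from any good sequence, and let $(H_\infty,\vartheta_\infty)$ be the weak limit of $\b_i^{-1}(H_i,\vartheta_i)$ in $L^2(\omega)$. By \eqref{eqn:mass-upper} and \eqref{eqn:mass-lower}, $m_{i,1}$ is bounded in $L^1_{\loc}$, so $\b_im_{i,1}\to0$ there. By (ii), the tempered distribution $\Div\Div H_\infty+\Delta\vartheta_\infty$ is annihilated by convolution with $\gamma_1$. Hence it vanishes.

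Let $X$ be the space of vector fields with $\int(|D\zeta|^2+(1+|y|)^{-2}|\zeta|^2)\omega<\infty$, in which $C_c^\infty$ is dense. The Laplacian maps the weighted space $W^{2,2}_{7/2}$ onto $L^2_{3/2}=L^2(\omega)$; see \cite{McO79}, and \cite{Bar86} for the notation. Solving $\Delta Y=H_\infty$ and putting $\zeta_0:=-\Div Y\in X$, we have $\Delta\zeta_0=-\Div H_\infty$. The function $\vartheta_\infty-\Div\zeta_0\in L^2(\omega)$ is then harmonic, so it is affine, say $p_0+\sum p_jy_j$. It is the divergence of the harmonic field with components $p_0y_j/n+p_j(y_j^2-y_{j+1}^2)/2$, indices being taken modulo $n$. Adding this field to $\zeta_0$, we achieve
\begin{equation}\label{eqn:zeta}
\zeta_0\in X,\qquad\Delta\zeta_0=-\Div H_\infty,\qquad\Div\zeta_0=\vartheta_\infty .
\end{equation}

To obtain strong convergence we also need a correction depending on $i$. Let $z_i:=(1-\Delta)^{-1}\Div H_i$, so that $\Div H_i+\Delta z_i=z_i$. The kernel of $(1-\Delta)^{-1}$ decays exponentially. The Calder\'on--Zygmund estimates therefore give, for $2\leq p<\infty$,
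\begin{equation}\label{eqn:z}
\begin{gathered}
\sup_x\|z_i\|_{W^{1,p}(B_1(x))}\leq C_p\e_i,\\
\int(|z_i|^p+|Dz_i|^p)\omega\leq C_p\int|H_i|^p\omega\leq C_p\e_i^{p-2}\b_i^2 .
\end{gathered}
\end{equation}
Thus $\b_i^{-1}z_i$ converges weakly in $X$ and strongly in $L^2_{\loc}$ to some $z$ with $\Div H_\infty+\Delta z=z$.

Let $Z_i$ be the set where the maximal function of $|Dz_i|$ exceeds $\sqrt{\e_i}$. For large $i$, only balls of radius less than one contribute to it, by \eqref{eqn:z}. So
\[
\int_{Z_i}\omega\leq C\e_i^{-2}\int|Dz_i|^4\omega\leq C\b_i^2 .
\]
The usual Lipschitz truncation gives a $C\sqrt{\e_i}$-Lipschitz map $\bar z_i$ which equals $z_i$ outside $Z_i$. It tends to zero locally uniformly. By H\"older's inequality and \eqref{eqn:z} with $p=4$,
\[
\int|D\bar z_i-Dz_i|^2\omega\leq C\e_i\int_{Z_i}\omega+2\int_{Z_i}|Dz_i|^2\omega\leq C\e_i\b_i^2 .
\]
Choose $\zeta_i\in C_c^\infty$ converging to $\zeta_0-z$ in $X$ so slowly that $\b_i\|\zeta_i\|_{C^1}\to0$. Let $\xi_i$ be a sufficiently fine mollification of $\bar z_i+\b_i\zeta_i$. Then $\xi_i(0)\to0$, $\|D\xi_i\|_{L^\infty}\to0$, and $\b_i^{-1}D\xi_i\rightharpoonup D\zeta_0$ in $L^2(\omega)$. Since $\Delta(\zeta_0-z)=-z$, we also have
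\begin{equation}\label{eqn:div}
\b_i^{-1}\Div(H_i+D\xi_i)\to0\qquad\text{in }W^{-1,2}_{\loc}.
\end{equation}

Put $\Psi_i:=\mathrm{id}+\xi_i$, and denote by primes the quantities associated with $(\Psi_i)_*\hat g_i$. The sequence $\Psi_i\circ F_i$ is good, because $|\hat g_i'-I|\circ\Psi_i\leq C(|\hat g_i-I|+|D\xi_i|)$. For a test function $\varphi$, a change of variables gives
\[
\int H_i'\nabla\varphi\,dy=\int\big(H_i+D\xi_i+D\xi_iH_i\big)\nabla(\varphi\circ\Psi_i)\,dy .
\]
So \eqref{eqn:div} implies $\b_i^{-1}\Div H_i'\to0$ in $W^{-1,2}_{\loc}$. Finally,
\[
\vartheta_i'\circ\Psi_i=\frac{1+\vartheta_i}{\det D\Psi_i}-1=\vartheta_i-\Div\xi_i+o(1)|D\xi_i| .
\]
Composition with $\Psi_i$ does not affect weak limits in $L^2_{\loc}$. Hence $\b_i^{-1}\vartheta_i'\rightharpoonup\vartheta_\infty-\Div\zeta_0=0$.
\end{proof}

From now on we use the gauges of Claim~\ref{claim:gauge}. Let $H\in L^2(\omega)$ be the weak limit of $\b_i^{-1}H_i$. It is symmetric and divergence free. We write $(\curl H)_{jkm}:=\partial_jH_{km}-\partial_kH_{jm}$.

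\begin{claim}\label{claim:coercive}
We have $\b_i^{-1}(\hat g_i-I)\to-H$ strongly in $L^2_{\loc}$, and $H\in W^{1,2}_{\loc}$ with $\int|\nabla H|^2e^{-|y|^2/2}\,dy<\infty$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:coercive}]
Since $\hat g_i^{-1}-I=(H_i-\vartheta_iI)/(1+\vartheta_i)$, we have $J_i=(\frac18+o(1))|H_i-\vartheta_iI|^2$ uniformly. Also $\b_i^{-1}(H_i-\vartheta_iI)\rightharpoonup H$. So there is a Radon measure $\nu\geq0$ with
\[
\b_i^{-2}|H_i-\vartheta_iI|^2\,dy\rightharpoonup|H|^2\,dy+\nu,\qquad\int\omega\,d\nu<\infty .
\]
We pass to the limit in Lemma~\ref{lma:expansion}, at first with center $0$ and scale $1$.

Let $u_i$ be unit vectors in $\mathcal H$ converging weakly to $u$. By \eqref{eqn:poincare}, the contribution of $\{|y|>R\}$ to $\b_i^{-1}\ell_{\hat g_i}(u_i)$ tends to zero as $R\to\infty$, uniformly in $i$. On compact sets $u_i\to u$ strongly in $L^2$. Moreover, $\b_i^{-1}H_i\nabla u_i\to H\nabla u$ in the sense of distributions, because $\b_i^{-1}\Div H_i\to0$ strongly in $W^{-1,2}_{\loc}$. Hence
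\[
\b_i^{-1}\ell_{\hat g_i}(u_i)\to\big\la\big(H(y,y)-\tfrac12\tr H\big)u-Hy\cdot\nabla u\big\ra=-\tfrac12\la Hy\cdot\nabla u\ra .
\]
In the last step we used $\Div(\gamma_1Hy)=(\tr H-2H(y,y))\gamma_1$. It follows that, for every polynomial vector field $Y$ with $\Div(\gamma_1Y)=0$,
\begin{equation}\label{eqn:ell}
\limsup_i\b_i^{-2}\|\ell_{\hat g_i}\|^2\leq\tfrac14\la|Hy-Y|^2\ra .
\end{equation}

Let $E:=\la\curl H\ra$, where derivatives of $H$ are understood as distributions, and define $Y$ by $\gamma_1Y_k:=-\partial_j(E_{jkm}y_m\gamma_1)$. As $E_{jkm}$ is skew in $j,k$, we have $\Div(\gamma_1Y)=0$. Also $\la|Y|^2\ra\leq C|E|^2$. Using
\begin{equation}\label{eqn:hermite}
y_ly_m\gamma_1=\tfrac14\partial_l\partial_m\gamma_1+\tfrac12\delta_{lm}\gamma_1
\end{equation}
and $\Div H=0$, we compute
\[
\la Hy\cdot Y\ra=E_{jkm}\la y_ly_m\partial_jH_{kl}\ra=\tfrac12E_{jkm}\la\partial_jH_{km}\ra=\tfrac14|E|^2 .
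\]
We insert a small multiple of $Y$ into \eqref{eqn:ell} and use \eqref{eqn:hermite} once more. This gives
\[
\limsup_i\b_i^{-2}\|\ell_{\hat g_i}\|^2\leq\tfrac14\la|Hy|^2\ra-c|E|^2=\tfrac18\la|H|^2\ra+\tfrac1{16}\la\partial_l\partial_m(H^2)_{lm}\ra-c|E|^2 .
\]
On the other hand, $\b_i^{-2}\la J_i\ra\to\frac18\la|H|^2\ra+\frac18\int\gamma_1\,d\nu$. The two terms $\frac18\la|H|^2\ra$ cancel in Lemma~\ref{lma:expansion}, and the error terms there are $o(\b_i^2)$.

The same computation applies to $\hat g_i(a+r\,\cdot)$ for any fixed $a$ and $r$. Scaling back, we obtain pointwise on $\R^n$ that
\begin{equation}\label{eqn:key}
\liminf_im_{i,r}\geq\frac1{2r^2}\,\nu*\gamma_r+c\,|\curl H*\gamma_r|^2-\frac14\,\partial_l\partial_m(H^2)_{lm}*\gamma_r .
\end{equation}
We integrate \eqref{eqn:key} against $\gamma_{\sqrt{4-r^2}}$. Fatou's lemma applies by \eqref{eqn:mass-lower}, and \eqref{eqn:mass-upper} yields
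\[
\frac1{2r^2}\int\gamma_2\,d\nu+c\int|\curl H*\gamma_r|^2\gamma_{\sqrt{4-r^2}}\leq C+\frac14\int(H^2)_{lm}\partial_l\partial_m\gamma_2 .
\]
The right hand side is finite and independent of $r$. Letting $r\to0$, we conclude that $\nu=0$ and $\int|\curl H|^2\gamma_2<\infty$.

The vanishing of $\nu$ gives the strong convergence. The rows of $H$ are divergence free, so the local div--curl estimate gives
\[
\int_{B_1(x)}|\nabla H|^2\leq C\int_{B_2(x)}|\curl H|^2+|H|^2\leq Ce^{(|x|+2)^2/4}.
\]
Summing over unit balls proves the claim.
\end{proof}

It remains to estimate the excess. For almost every $y$, let $P_y(x):=H(y)+\nabla H(y)(x-y)$. Every affine field of symmetric matrices is a symmetrized gradient. So there is a quadratic vector field $q$ with
\[
\sym Dq=-\tfrac12P_y,\qquad|Dq(x)|\leq C\big(|H(y)|+|\nabla H(y)||x-y|\big).
\]
We test $\E_{\hat g_i}(y,r)$ with $v:=\mathrm{id}+\b_iq$, and write $Dv\,\hat g_i^{-1/2}=I+X_i$. On $B_1(y)$ we have $X_i\to0$ uniformly, so $\dist(I+X_i,\SO(n))\leq|\sym X_i|+o(1)|X_i|$. There, $\b_i^{-1}X_i\to Dq+\frac12H$ in $L^2$ by Claim~\ref{claim:coercive}. Outside $B_1(y)$ we use
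\[
e(v)\leq C\big(\b_i^2|Dq|^2+|\hat g_i-I|^2\big),\qquad\omega_{y,r}(x)\leq r^3|x-y|^{-n-3}.
\]
Altogether, for $r\leq1$,
\begin{equation}\label{eqn:competitor}
\begin{split}
\limsup_i\b_i^{-2}\E_{\hat g_i}(y,r)&\leq C\int_{B_1}|H(y+x)-P_y(y+x)|^2\omega_{0,r}(x)\,dx\\
&\quad+Cr^3\big((1+|y|)^{n+3}+|H(y)|^2+|\nabla H(y)|^2\big).
\end{split}
\end{equation}
By Claim~\ref{claim:coercive} and the continuity of translations in $L^2$, the function
\[
\begin{split}
T(x)&:=|x|^{-2}\int|H(y+x)-P_y(y+x)|^2e^{-|y|^2}dy\\
&\leq\int_0^1\!\!\int|\nabla H(y+sx)-\nabla H(y)|^2e^{-|y|^2}dy\,ds
\end{split}
\]
is bounded on $B_1$ and tends to zero as $x\to0$. The integral of \eqref{eqn:competitor} against $r^{-2}e^{-|y|^2}dy$ is therefore at most
\[
C\int_{B_{1/r}}T(rx)|x|^2\omega(x)\,dx+Cr,
\]
which tends to zero with $r$ since $|x|^2\omega\in L^1$.

Finally, the $F_i$ converge locally uniformly to a rotation $S$. By \eqref{eqn:excess} and \eqref{eqn:excess-gauge}, $\E_\infty(y,r)\leq C\limsup_i\b_i^{-2}\E_{\hat g_i}(Sy,r)$. This completes the proof.
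\end{proof}

\section{Preservation of scalar curvature bounds}\label{sec:scalar}

We now compare the failure of the lower bound along the flow with the excess, and apply Proposition~\ref{prop:decay} at a point where their ratio is almost maximal.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $g$ and $\kappa$ be as in the theorem, with $\e$ in place of $\e_0$. For $x\in\R^n$ and $t\in(0,1]$, put $d(x):=(1-|x|)^+$ and
\[
\rho:=\frac{d(x)}{\sqrt t},\qquad\Pi:=\frac{\sqrt t}{(\sqrt t+d(x))^3}=\frac1{t(1+\rho)^3}.
\]
We further define
\[
f:=\big(\kappa-\scal(g(t))-\Pi\big)^+,\qquad\b^2:=\E_g(x,\sqrt t)+(1+\rho)^{-3}.
\]
We must show that $f\equiv0$ if $\e$ is small.

Since $\rho\leq t^{-1/2}$, we have $t^{3/2}\leq8\b^2$, and so $|t\kappa|\leq4\e\b^{4/3}$. At a point where $f>0$, \eqref{eqn:scal-evo} gives $(1+\rho)^{-3}\leq C\e$. There $\rho$ is large and $\b^2\leq C\e$. The rescaled metric $g(x+\sqrt t\,\cdot)$ satisfies $\OSC(t\kappa)$ on $B_\rho$, so Lemma~\ref{lma:crude} gives $tf\leq C\b^2$. Thus
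\[
\Theta:=\sup_{\R^n\times(0,1]}\frac{tf}{\b^2}<\infty .
\]

Suppose that the theorem fails. Then there are counterexamples with $\e\to0$, whose suprema $\Theta_i$ are positive. For the $i$-th one, choose a point $(x_i,t_i)$ where $tf>\frac12\Theta_i\b^2$, and let $\rho_i,\b_i$ be the values of $\rho,\b$ there. We rescale parabolically so that this point becomes $(0,1)$. Denote the rescaled metrics and lower bounds by $g_i$ and $\kappa_i$. Likewise, let
\[
f_i(y,s):=t_if(x_i+\sqrt{t_i}y,t_is),\qquad\Pi_i(y,s):=t_i\Pi(x_i+\sqrt{t_i}y,t_is).
\]
By the previous paragraph, all hypotheses of Proposition~\ref{prop:decay} hold. We pass to the subsequence it provides.

We have $\Pi_i(y,s)=\sqrt s\,(\sqrt s+d_i(y))^{-3}$, where $d_i\geq0$ is $1$-Lipschitz and $d_i(0)=\rho_i\to\infty$. Hence $\Pi_i(0,1)\leq\b_i^2$ and, for $s\in(0,1]$,
\begin{equation}\label{eqn:Pi}
\frac{\Pi_i(y,s)}{\Pi_i(0,1)}\to\sqrt s,\qquad\frac{\Pi_i(y,s)}{\Pi_i(0,1)}\leq s^{-1}(1+|y|)^3 .
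\end{equation}
Put $u_i:=f_i/(\Theta_i\b_i^2)$ and $u:=\limsup_iu_i$. By the definition of $\Theta_i$,
\[
u_i(y,s)\leq\b_i^{-2}\big(s^{-1}\E_{g_i}(y,\sqrt s)+\Pi_i(y,s)\big).
\]
Together with \eqref{eqn:excess} and \eqref{eqn:Pi}, this shows that $u_i(y,s)\leq C_s(1+|y|)^{n+3}$ and $u(y,s)\leq s^{-1}\E_\infty(y,\sqrt s)+\sqrt s$. Proposition~\ref{prop:decay} now gives
\begin{equation}\label{eqn:trace}
\lim_{s\to0}\int u(y,s)e^{-|y|^2}\,dy=0,\qquad\text{whereas}\qquad u(0,1)\geq\tfrac12 .
\end{equation}

Fix $0<s'<s\leq1$ and $y\in\R^n$. Let $\mathcal K_i(z)$ be the fundamental solution of $\partial_t-g_i^{jk}(t)\partial_j\partial_k$ from $(z,s')$ to $(y,s)$. It is non-negative and has integral one in $z$. On $[s',s]$ the coefficients converge to $\delta^{jk}$ uniformly with all derivatives. So by \cite[Chapter 1]{Fri64}, for large $i$,
\[
\mathcal K_i(z)\leq C_1(s-s')^{-n/2}\exp\Big(-\frac{|y-z|^2}{C_1(s-s')}\Big),\qquad C_1=C_1(n).
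\]
By \eqref{eqn:scal-evo}, $\kappa_i-\scal(g_i)$ is a bounded subsolution on this interval. Therefore
\[
f_i(y,s)\leq\int\mathcal K_if_i(\cdot,s')+\Big(\int\mathcal K_i\Pi_i(\cdot,s')-\Pi_i(y,s)\Big)^+ .
\]
By \eqref{eqn:Pi} and $\sqrt{s'}<\sqrt s$, the last term vanishes for large $i$. We divide by $\Theta_i\b_i^2$ and use the polynomial bound on $u_i$ to apply Fatou's lemma to the upper limit. The result is
\begin{equation}\label{eqn:submean}
u(y,s)\leq C_1(s-s')^{-n/2}\int\exp\Big(-\frac{|y-z|^2}{C_1(s-s')}\Big)u(z,s')\,dz .
\end{equation}
Take $s=s_0:=\min\{\frac12,\frac1{2C_1}\}$. The exponential in \eqref{eqn:submean} is then at most $e^{2|y|^2}e^{-|z|^2}$. Letting $s'\to0$ and using \eqref{eqn:trace}, we find $u(\cdot,s_0)\equiv0$. Now \eqref{eqn:submean} with $s'=s_0$ and $s=1$ gives $u(0,1)=0$. This contradicts \eqref{eqn:trace}.
\end{proof}

\section{Approximation and rigidity}\label{sec:approx}

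Let $g$ be a continuous metric on a closed manifold. We recall from \cite{Sim02} and \cite[Section 3]{BG19} the following facts about the Ricci--DeTurck flow with a smooth background sufficiently close to $g$. For all initial metrics in a $C^0$-neighborhood of $g$, the flow exists on a common time interval $(0,T]$, stays uniformly equivalent to the background, and satisfies $|\tilde\nabla^kg(t)|\leq C_kt^{-k/2}$, where $\tilde\nabla$ is the background connection. It attains its initial data uniformly. If the initial metrics converge uniformly, then the flows converge smoothly for $t>0$.

The following lemma is essentially contained in \cite{Bam16,BG19}. We include the short argument.

\begin{lma}\label{lma:global}
Suppose that every point of $M$ has a neighborhood on which $g$ is a uniform limit of smooth metrics $g_j$ with $\scal(g_j)\geq\kappa-o(1)$. Then $\scal(g(t))\geq\kappa$ for all $t\in(0,T]$.
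\end{lma}

\begin{proof}
Fix $x\in M$. Using a cutoff function, we may assume that the $g_j$ are smooth on $M$, converge uniformly to $g$, and have $\scal(g_j)\geq\kappa-o(1)$ on a background ball $B(x,2r)$.

On $[t/2,t]$, the function $\scal(g_j(\cdot))$ is bounded by $Ct^{-1}$ and is a supersolution of a heat equation with drift bounded by $Ct^{-1/2}$. Gaussian bounds for its kernel give, for every $s>0$,
\[
\inf_{B(x,s)}\scal(g_j(t))\geq\inf_{B(x,s+t^{1/4})}\scal(g_j(t/2))-Ct^{-1}e^{-ct^{-1/2}},
\]
with constants independent of $j$. We iterate this over the times $2^{-k}t$. If $t$ is small, independently of $j$, the radii increase by less than $r$ in total and the errors sum to less than $t$. As $g_j(\cdot)$ is smooth up to time zero, we obtain $\scal(g_j(t))\geq\kappa-o(1)-t$ on $B(x,r)$.

Letting $j\to\infty$ and covering $M$, we get $\min_M\scal(g(t))\geq\kappa-t$ for small $t$. The lemma follows because $\min_M\scal(g(t))$ is non-decreasing.
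\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:smooth} and Lemma~\ref{lma:closed} show that (a) implies (b). The implications from (b) to (c) and from (d) to (a) are clear.

Assume (c), and fix a point of $M$. Choose coordinates centered there with $g(0)=I$. After scaling, we may assume that $|g-I|\leq\e_0$ on $B_2$, that $|\kappa|\leq\e_0$, and that $g$ satisfies $\OSC(\kappa)$ on $B_1$. With a cutoff function, we extend $g|_{B_1}$ to a uniformly continuous metric on $\R^n$ which is $\e_0$-close to $I$. Its Ricci--DeTurck flow converges uniformly to $g$ on $B_1$ as $t\to0$. By Theorem~\ref{thm:local}, this flow has scalar curvature at least $\kappa-8\sqrt t$ on $B_{1/2}$. Scaling back and applying Lemma~\ref{lma:global}, we obtain (d).

Formula \eqref{eqn:duality} is the equivalence of (a) and (b) for all $\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:measure}]
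By Proposition~\ref{prop:smooth} and Lemma~\ref{lma:closed}, the limit satisfies $\OSC(\kappa)$. The conclusion follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
By Theorem~\ref{thm:main}, $\scal(g(t))\geq0$ for $t>0$. We now argue as in \cite{BG19}. Since $M$ has no metric of positive scalar curvature, the strong maximum principle forces $\scal(g(t))\equiv0$, and hence $\Ric(g(t))\equiv0$. So the manifolds $(M,g(t))$ are all isometric to one another. As $t\to0$, they converge to $(M,d_g)$ in the Gromov--Hausdorff sense. Therefore $(M,d_g)$ is isometric to each of them.
\end{proof}

\end{document}
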